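\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\K}{\mathcal K}
\newcommand{\V}{\mathcal V}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sX}{\mathsf X}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Gaussian kernels on Schatten classes]
{Gaussian kernels on Schatten classes have only Gaussian maximizers}
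\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{47A30, 47B10, 81P45, 42B35}

\keywords{Complex hypercontractivity, Gaussian kernel, Schatten class,
Gaussian channel, entanglement of formation}

\begin{document}

\begin{abstract}
We prove that the norm of a Gaussian kernel from the Schatten class $S_p$ to
$S_q$, $1\le p\le2\le q\le\infty$, is determined by Gaussians and is
multiplicative under tensoring with an arbitrary kernel. No positivity or
symmetry is assumed, and the number of modes is arbitrary. This gives the
analogue of Weissler's criterion for the quantum Ornstein--Uhlenbeck semigroup
when $1<p\le2\le q<\infty$. It also shows that the entanglement of formation of
every Gaussian state is additive and is attained by a Gaussian decomposition,
and that Gaussian encodings attain the classical capacity of every bosonic
Gaussian channel. The proof is a second variation argument.
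\end{abstract}

\maketitle

\section{Statement and proof idea}

For $1<p\le q<\infty$, the complex noise operator $T_z$ is a contraction from
$L^p$ to $L^q$ exactly when
\begin{equation}\label{eq:classical}
  M_z^{\mathsf T}\diag(q-1,1)M_z\preceq\diag(p-1,1),
  \qquad
  M_z:=\begin{pmatrix}\Rea z&-\Ima z\\ \Ima z&\Rea z\end{pmatrix}.
\end{equation}
On the Hamming cube this is the combined work of Beckner~\cite{Beckner},
Weissler~\cite{Weissler}, Ivanisvili--Nazarov~\cite{IN}, and
Huang--Ivanisvili~\cite{HI}, from whom we take the matrix formulation. In Gauss
space the criterion is explained by Lieb's theorem~\cite{Lieb}: the
$L^p\to L^q$ norm of a Gaussian kernel can be computed on Gaussian functions.

The corresponding principle for operators is known as the Gaussian optimizer
problem; see \cite{HW,DTGA}. Lieb's proof starts from the multiplicativity of
$L^p\to L^q$ norms under tensor products. For Schatten norms and for output
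entropies this fails in general \cite{HaydenWinter,Hastings}, and progress has
relied on additional symmetry. Giovannetti--Holevo--Garc\'ia-Patr\'on~\cite{GHG}
and Giovannetti--Holevo--Mari~\cite{GHM} determined the minimal output entropy,
the $S_1\to S_q$ norms, and the classical capacity of gauge-covariant and
gauge-contravariant Gaussian channels. Frank--Lieb~\cite{FL17} found the
$S_p\to S_p$ norms in the gauge-covariant case, and
De~Palma--Trevisan--Giovannetti~\cite{DTG} found the $S_p\to S_q$ norms of the
one-mode quantum-limited attenuator and amplifier. Recently
Qiu--Xiong~\cite{QX} proved the sharp Hausdorff--Young inequality for the Weyl
transform, a particular Gaussian kernel from $L^p$ to $S_{p'}$.

We treat all Gaussian kernels, and it is convenient to do so in multilinear
form. A \emph{Gaussian} is a square integrable function $e^P$, where $P$ is a
complex polynomial of degree two. Let $N=\frac12(-\Delta+\abs x^2-m)$ be the
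number operator on $\R^m$. A tempered distribution $\Xi$ is a \emph{Gaussian
kernel} if $e^{-\varepsilon N}\Xi$ is a Gaussian for every $\varepsilon>0$.
This allows oscillatory kernels and kernels supported on subspaces.

For $f\in L^2(\R^a)\otimes L^2(\R^b)$, let $\norm f_p$ be the $\ell^p$ norm of
its Schmidt coefficients. Equivalently, $\norm f_p$ is the $S_p$ norm of the
operator with kernel $f(x,y)$. We call $x$ the row variable and $y$ the column
variable. Fix $a_j,b_j\ge0$ and exponents $p_j$, $1\le j\le k$, and put
$m_j=a_j+b_j$ and $m=\sum m_j$. For a tempered distribution $\Xi$ on $\R^m$, set
\begin{equation}\label{eq:C}
  C(\Xi):=\sup
  \frac{\abs{\ip{\Xi}{f_1\otimes\dots\otimes f_k}}}
  {\norm{f_1}_{p_1}\cdots\norm{f_k}_{p_k}},
\end{equation}
where $f_j$ runs over the nonzero Schwartz functions on
$\R^{a_j}\times\R^{b_j}$. Let $G(\Xi)$ be the same supremum over Gaussians.
Given a second distribution $\Xi'$, with its own dimensions, we define
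$C(\Xi\otimes\Xi')$ by joining, for each $j$, the two row variables and the two
column variables.

\begin{theorem}\label{thm:main}
Let $p_1,\dots,p_k\in[1,2]$ and let $\Xi$ be a Gaussian kernel. Then
\[
  C(\Xi)=G(\Xi),
  \qquad
  C(\Xi\otimes\Xi')=C(\Xi)\,C(\Xi')
\]
for every nonzero tempered distribution $\Xi'$. If $\Xi$ is a Gaussian and all
$p_j>1$, then the supremum \eqref{eq:C} is attained, and it is attained only by
Gaussians.
\end{theorem}

The case $k=2$, $p_1=p$, $p_2=q'$ is the statement about maps $S_p\to S_q$.

The first application is to complex hypercontractivity. Let $R=(x,-i\nabla)$ be
the vector of canonical operators on $L^2(\R^n)$. Fix $\beta>0$, let
$\sigma=e^{-\beta N}/\tr e^{-\beta N}$, and put
$\norm X_{s,\sigma}=\norm{\sigma^{1/2s}X\sigma^{1/2s}}_s$. Define $T_z$ on the
linear span of the Wick exponentials by
\[
  T_ze_u=e_{zu},
  \qquad
  e_u:=\exp\bigl(u\cdot R-\tfrac12\tr\sigma(u\cdot R)^2\bigr),
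  \qquad u\in\C^{2n}.
\]
Then $T_{e^{-t}}$ is the quantum Ornstein--Uhlenbeck semigroup. With
$s'=s/(s-1)$, set
\begin{equation}\label{eq:D}
  D_s:=\diag\left(\frac{\sinh(\beta/2s')}{\sinh(\beta/2s)},\
  \frac{\cosh(\beta/2s')}{\cosh(\beta/2s)}\right).
\end{equation}

\begin{theorem}\label{thm:weissler}
Let $1<p\le2\le q<\infty$, $n\ge1$, and $z\in\C$. The inequality
$\norm{T_zX}_{q,\sigma}\le\norm X_{p,\sigma}$ holds for all $X$ in the span of
the $e_u$ if and only if
\[
  M_z^{\mathsf T}D_qM_z\preceq D_p.
\]
\end{theorem}

As $\beta\to0$ the condition becomes \eqref{eq:classical}. For real $z$,
hypercontractivity of this semigroup was proved by Carbone--Sasso~\cite{CS}.
Beigi--Rahimi-Keshari~\cite{BR} found the optimal logarithmic Sobolev constants
for one mode; see also \cite{SXZ}.

The second application is to Gaussian states and channels. We write
$S(\rho)=-\tr\rho\log\rho$. For a bipartite unit vector $\psi$, $S(\psi)$ is the
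entropy of either marginal. Covariance matrices are normalized so that the
vacuum has covariance $I$, and a covariance matrix is \emph{pure} if it belongs
to a Gaussian unit vector. For a bipartite bosonic system define
\[
  E_F(\rho):=\inf\int S(\psi)\dd\pi(\psi),
  \qquad
  E_G(\gamma):=\min_{\gamma_g\preceq\gamma}S(g).
\]
The infimum is over probability measures on pure states with barycenter $\rho$.
The minimum is over Gaussian unit vectors $g$, and $\gamma_g$ is the covariance
matrix of $g$. These are the entanglement of formation and its Gaussian
version~\cite{WGKWC}.

A \emph{Gaussian channel} is a map $\Phi(\rho)=\tr_{\rm env}V\rho V^*$, where
the isometry $V$ adds vacuum modes and then applies a Gaussian unitary. Let
$s_\Phi(\gamma)$ be the output entropy of a Gaussian input with covariance
$\gamma$. For a real matrix $H\succ0$ put $\widehat H=2\,R\cdot HR$, and fix
$\mathcal E$ larger than the lowest eigenvalue of $\widehat H$. Let $\chi_n$ be
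the supremum of
\[
  S(\Phi^{\otimes n}\rho)-\int S(\Phi^{\otimes n}\omega)\dd\pi(\omega)
\]
over ensembles $\pi$ whose barycenter $\rho$ has total mean energy at most
$n\mathcal E$, the energy of each input being $\widehat H$. The classical
capacity under this constraint is $\lim\chi_n/n$; see \cite{Holevo}.

\begin{theorem}\label{thm:channels}
The following statements hold for any number of modes.
\begin{enumerate}
\item[(a)] Let $1\le p\le2\le q\le\infty$, or $p=1<q\le\infty$. For a Gaussian
channel $\Phi$, the norm $\norm\Phi_{p\to q}$ is the supremum over Gaussian
states, and $\norm{\Phi\otimes\Psi}_{p\to q}
=\norm\Phi_{p\to q}\norm\Psi_{p\to q}$ for every channel $\Psi$.
\item[(b)] Every bipartite state $\rho$ with finite covariance matrix $\gamma$
satisfies $E_F(\rho)\ge E_G(\gamma)$, with equality if $\rho$ is Gaussian.
Moreover, $E_F$ is additive on Gaussian states.
\item[(c)] For every Gaussian channel and every $n\ge1$,
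\[
  \frac{\chi_n}n=\max\bigl\{s_\Phi(\gamma)-s_\Phi(\gamma_0):
  \gamma_0\text{ pure},\ \gamma_0\preceq\gamma,\
  \tr H\gamma\le\mathcal E\bigr\}.
\]
\end{enumerate}
\end{theorem}

The equality in (b) was proved for symmetric two-mode states by
Giedke--Wolf--Kr\"uger--Werner--Cirac~\cite{GWKWC}, and general two-mode states
are considered in \cite{MM}. We claim no novelty for two-mode states or for the
symmetric channels mentioned above. To our knowledge the general statements are
new. The method requires $p_j\le2$, so Theorem~\ref{thm:weissler} leaves open
the exponents lying strictly on one side of two.

\subsection*{A guide to the proof}

\emph{Recognizing a Gaussian.}
Apply to $f$ all real linear combinations of the centered canonical operators.
The resulting vectors form a real subspace $\V$. It is a complex subspace
exactly when $f$ has a full set of annihilation operators, that is, when $f$ is
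Gaussian. To measure the defect, let $F$ be the symplectic reflection in $\V$
and put $L=\log\abs F$. This operator has finite rank, and it vanishes only if
$\V$ is complex.

\emph{What maximality gives.}
At a maximizer, the Hermitian part of the Hessian of the Schatten norm defines
an inner product. In this inner product the canonical commutation relations keep
their usual form, and we use it to define $L$. The second variation says that an
operator $\sX=\sA+\sB$ is a contraction. Here $\sA$ comes from the multilinear
form, and $\sB$ is the remaining part of the Hessians of the norms.

\emph{Three traces.}
The operator $\sA$ only couples different functions, while $L$ acts on each
function separately. Hence $\tr(\sA L)=0$. The equations annihilating $\Xi$
prescribe $\sX$ on a subspace, and a Riccati flow then gives $\tr(\sX L)>0$
unless $L=0$. Finally, the hypothesis $p_j\le2$ and the three lines theorem give
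$\tr(\sB L)\le0$. Therefore $L=0$. The argument never acts on the variables of
$\Xi'$, so it proves multiplicativity at the same time.

\emph{Borrowed ideas.}
Identifying a maximizer by summing second variations over a distinguished family
of directions is the strategy of Frank--Lieb~\cite{FL12}. The Hessian of the
Schatten norm is also the main tool in \cite{QX}. Convexity along geodesics of
covariance matrices has been used for Brascamp--Lieb constants~\cite{SVY} and
for log-determinant entanglement measures~\cite{LHAW}. The last step uses the
convex dual of $E_F$, as in \cite{AB}, and the relation between $E_F$ and
capacity from \cite{MSW}.

\section{Detailed step-by-step proof}

\subsection{Step 1: two trace inequalities}

Inner products are antilinear in the first variable. We regard a complex Hilbert
space $\K$ as a real Hilbert space with scalar product
$\Rea\ip\cdot\cdot$ and symplectic form $\Ima\ip\cdot\cdot$. Symmetry and traces
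of operators on $\K$ always refer to this real structure.

Let $\V\subset\K$ be a finite-dimensional real subspace which is
\emph{symplectic}, meaning that $\Ima\ip\cdot\cdot$ is nondegenerate on it. Let
$F$ equal $1$ on $\V$ and $-1$ on its symplectic complement. Write its polar
decomposition as
\[
  F=Oe^L,\qquad L=L_\V:=\log\abs F.
\]
The map $F$ preserves $\V+i\V$ and equals $-1$ on the orthogonal complement of
that space. Thus $L$ is symmetric, has finite rank, and is supported on
$\V+i\V$. Since $F$ preserves the symplectic form, so do $e^L$ and $O$. Hence
$L$ is antilinear and $O$ is complex linear. From $F=F^{-1}$ and uniqueness of
the polar decomposition we get $O^2=1$ and $OL=-LO$. It follows that
$e^{L/2}Fe^{-L/2}=O$, and so
\begin{equation}\label{eq:midpoint}
  \V_0:=e^{L/2}\V=\ker(O-1)
\end{equation}
is a complex subspace. The operator $L$ maps $\V_0$ into $\V_0^\perp$ and
$\V_0^\perp$ into $\V_0$. If $L=0$, then $\V$ itself is complex.

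\begin{lemma}[The kernel term]\label{lem:kernel}
Let $\sX$ be a symmetric operator on $\K$ with $\norm\sX\le1$. Suppose that
there is a real subspace $\mathcal P\subset\V\times\V$ with
$\dim\mathcal P=\dim\V$ such that every nonzero $(e,e')\in\mathcal P$ satisfies
\begin{equation}\label{eq:graph}
  \sX(e+ie')=-(e-ie'),
  \qquad
  \norm{e-ie'}<\norm{e+ie'}.
\end{equation}
If $L\ne0$, then $\tr(\sX L)>0$.
\end{lemma}

\begin{proof}
Write $c=\cosh tL$ and $s=\sinh tL$, and put
\[
  P_t=c-s\sX,\qquad Q_t=c\sX-s,\qquad \sX_t=Q_tP_t^{-1}.
\]
The inverse exists because $\norm{\tanh tL}<1$. Since $c$ and $s$ commute and
$c^2-s^2=1$,
\begin{equation}\label{eq:PQ}
  P_t^{\mathsf T}Q_t=Q_t^{\mathsf T}P_t,
  \qquad
  P_t^{\mathsf T}P_t-Q_t^{\mathsf T}Q_t=1-\sX^2.
\end{equation}
Thus $\sX_t$ is a symmetric contraction. From $P_t'=-LQ_t$ and $Q_t'=-LP_t$ we
obtain $\sX_t'=-L+\sX_tL\sX_t$. Consequently,
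\begin{equation}\label{eq:riccati}
  \frac{\dd}{\dd t}\tr(\sX_tL)=-\tr L^2+\tr(\sX_tL\sX_tL)\le0.
\end{equation}

Let $(e,e')\in\mathcal P$ be nonzero and put $v=e+ie'$. Since $c$ is complex
linear and $s$ is antilinear, \eqref{eq:graph} gives
\[
  P_tv=e^{tL}e+ie^{tL}e',
  \qquad
  Q_tv=-(e^{tL}e-ie^{tL}e').
\]
By \eqref{eq:graph} and \eqref{eq:PQ}, $\norm{Q_tv}<\norm{P_tv}$. At $t=1/2$
both vectors lie in $\V_0$. The map $(e,e')\mapsto P_{1/2}v$ is injective, so by
counting dimensions it maps $\mathcal P$ onto $\V_0$. Therefore $\sX_{1/2}$
preserves $\V_0$ and has norm $\delta<1$ there. By symmetry it also preserves
$\V_0^\perp$. Since $L$ interchanges these two spaces,
\[
  \tr(\sX_{1/2}L)=0,
  \qquad
  \tr(\sX_{1/2}L\sX_{1/2}L)\le\delta\tr L^2.
\]
So \eqref{eq:riccati} is strict at $t=1/2$. Integration over $[0,1/2]$ finishes
the proof.
\end{proof}

\begin{lemma}[Convexity of singular values]\label{lem:three-lines}
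Let $U$ be an invertible real matrix, let $L$ be real symmetric, and let
$\phi:\R\to\R$ be convex. Then
$t\mapsto\tr\phi\bigl(\log\abs{e^{tL}Ue^{-tL}}\bigr)$ is convex.
\end{lemma}

\begin{proof}
Let $\lambda(t)$ be the vector of logarithms of the singular values, in
decreasing order. The sum of its first $l$ entries is
$\log\norm{\bigwedge^l(e^{tL}Ue^{-tL})}$. For complex $t$ this norm depends only
on $\Rea t$, so the sum is convex by the three lines theorem. The sum of all
entries is constant. Hence $\lambda(\frac{t+t'}2)$ is majorized by
$\frac12(\lambda(t)+\lambda(t'))$. Now use Karamata's inequality and the
convexity of $\phi$.
\end{proof}

For the next lemma let $\K$ be a countable orthogonal sum of copies of $\C^2$.
Fix $\tau_\nu\in[0,1]$ for each copy, and define the real subspaces
\begin{equation}\label{eq:row-column}
  \K_{\rm row}=\{(\xi_\nu,\tau_\nu\overline{\xi_\nu})_\nu:\xi\in\ell^2\},
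  \qquad
  \K_{\rm col}=\{(\tau_\nu\overline{\eta_\nu},\eta_\nu)_\nu:\eta\in\ell^2\}.
\end{equation}
They are symplectically orthogonal. On $\C^2$ put
$\Sigma(v_1,v_2)=(\overline{v_2},\overline{v_1})$.

\begin{lemma}[The norm term]\label{lem:norm}
Let $\theta:[0,1]\to\R$ be continuous and nondecreasing, with $\theta(0)=0$, and
put $\sB=\bigoplus_\nu\theta(\tau_\nu)\Sigma$. Suppose that the
finite-dimensional symplectic subspace $\V$ is the sum of a subspace of
$\K_{\rm row}$ and a subspace of $\K_{\rm col}$. Then $\tr(\sB L_\V)\le0$.
\end{lemma}

\begin{proof}
First suppose that there are finitely many copies and that
$\tau_\nu=\tanh r_\nu<1$. The matrix $U_0=\diag(1,-1)$ anticommutes with
$\Sigma$. Put
\[
  U=\bigoplus_\nu e^{r_\nu\Sigma}U_0e^{-r_\nu\Sigma}
   =\bigoplus_\nu U_0e^{-2r_\nu\Sigma}.
\]
This map equals $1$ on $\K_{\rm row}$ and $-1$ on $\K_{\rm col}$. It preserves
the symplectic form and the subspace $\V$, so it commutes with $F=Oe^L$. Hence
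$e^LUe^{-L}=OUO$ has the same singular values as $U$.

Let $\phi$ be an even function with $\phi'(u)=\theta(\tanh(u/2))$ for $u\ge0$.
It is convex and of class $C^1$. By Lemma~\ref{lem:three-lines}, the function
$h(t)=\tr\phi(\log\abs{e^{tL}Ue^{-tL}})$ is convex. Since $h(0)=h(1)$, we have
$h'(0)\le0$. On the other hand,
$\log\abs{U^{\mathsf T}}=-\log\abs U=\bigoplus2r_\nu\Sigma$, and differentiation
gives
\[
  h'(0)=\tr\bigl(\phi'(\log\abs{U^{\mathsf T}})L\bigr)
       -\tr\bigl(\phi'(\log\abs U)L\bigr)=2\tr(\sB L).
\]

In general, choose a basis of $\V$ consisting of vectors of the two forms in
\eqref{eq:row-column}. Replace $\tau_\nu$ by $(1-1/l)\tau_\nu$, and set
$\xi_\nu=\eta_\nu=0$ for $\nu>l$. As $l\to\infty$ the new vectors converge to
the old ones, so for large $l$ they span a symplectic subspace. The
corresponding operators $F$, $L$, and $\sB$ converge in norm, and the rank of
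$L$ stays bounded. The inequality therefore passes to the limit.
\end{proof}

We shall apply this lemma, for $1<p\le2$, to
\begin{equation}\label{eq:theta}
  \theta_p(\tau):=\frac{\tau^{p-1}-\tau}{1-\tau^p}
  =\frac{\sinh((2-p)x)}{\sinh(px)},
  \qquad \tau=e^{-2x},
\end{equation}
with $\theta_p(0)=0$ and $\theta_p(1)=(2-p)/p$. Since $0\le2-p<p$ and $u\coth u$
increases, the last quotient is nonincreasing in $x$. Thus $\theta_p$ is
continuous and nondecreasing on $[0,1]$.

\subsection{Step 2: the Hessian of the Schatten norm}

In Steps 2 and 3 the row and column spaces are $L^2(\R^a)\otimes\C^{a'}$ and
$L^2(\R^b)\otimes\C^{b'}$. A \emph{linear observable} is a real linear
combination of the identity and the canonical operators of $\R^{a+b}$. The
letter $Z$ denotes a complex linear combination of these operators.

Let $1<p\le2$ and $\norm f_p=1$. Write
\[
  f=\sum_{i\in I_+}s_i\,\varphi_i\otimes\chi_i,
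  \qquad
  f^\sharp:=\sum_{i\in I_+}s_i^{p-1}\varphi_i\otimes\chi_i,
  \qquad 0<s_i\le1.
\]
Then $\ip{f^\sharp}\cdot$ is the unique functional of norm one on $S_p$ that
equals one at $f$. Assume that $f^\sharp$ is a Schwartz function. Since
$s_i\le s_i^{p-1}$, we have $\sum s_i^2\norm{N^l\varphi_i}^2<\infty$ and
$\sum s_i^2\norm{N^l\chi_i}^2<\infty$ for every $l$. So $f$ is a Schwartz
function as well.

Complete $(\varphi_i)$ and $(\chi_i)$ to orthonormal bases, using two disjoint
sets of new indices, and put $s_i=0$ on the new indices. Let $\K_f$ be the space
of vectors $v=\sum v_{il}\,\varphi_i\otimes\chi_l$, summed over the pairs with
$s_i+s_l>0$, such that
\[
  \norm v_\K^2:=\sum k_{il}\abs{v_{il}}^2<\infty,
  \qquad
  k_{il}:=\frac{s_i^p-s_l^p}{s_i^2-s_l^2}.
\]
Quotients at $s_i=s_l$ are understood as limits. We have
\begin{equation}\label{eq:k-bounds}
  \tfrac12\le\tfrac p2\max(s_i,s_l)^{p-2}\le k_{il}\le\max(s_i,s_l)^{p-2}.
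\end{equation}
Thus $\K_f$ is a Hilbert space, continuously embedded in $L^2$. Also
$\ip fv_\K=\frac p2\ip{f^\sharp}v$. Put
$\tau_{il}=\min(s_i,s_l)/\max(s_i,s_l)$ and define
\[
  (\sB_fv)_{il}:=\theta_p(\tau_{il})\,\overline{v_{li}}
  \qquad(i,l\in I_+),
\]
all other entries being zero. The complex bilinear form $\ip{\sB_fv}w_\K$ is
symmetric and bounded, and
\begin{equation}\label{eq:k-theta}
  k_{il}\,\theta_p(\tau_{il})
  =\frac{s_is_l^{p-1}-s_ls_i^{p-1}}{s_i^2-s_l^2}.
\end{equation}

\begin{lemma}[Second order expansion]\label{lem:expansion}
If $v\in\K_f$ has finitely many nonzero entries and $\ip fv_\K=0$, then, for
real $\eta\to0$,
\[
  \norm{f+\eta v}_p
  =1+\frac{\eta^2}2\bigl(\norm v_\K^2-\Rea\ip{\sB_fv}v_\K\bigr)+o(\eta^2).
\]
\end{lemma}

\begin{proof}
Only a finite block $Y_\eta$ of the matrix $f+\eta v$ changes. Let
$\widetilde Y_\eta=\left(\begin{smallmatrix}0&Y_\eta\\
Y_\eta^*&0\end{smallmatrix}\right)$. The compression of the perturbation to
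$\ker\widetilde Y_0$ is zero. Hence the eigenvalues issuing from zero are
$O(\eta^2)$, and their contribution to $\tr\abs{\widetilde Y_\eta}^p$ is
$O(\abs\eta^{2p})=o(\eta^2)$. We may therefore replace $\abs x^p/p$ by a smooth
function $\phi$ that agrees with it near the nonzero eigenvalues and vanishes
near zero.

In an eigenbasis of $\widetilde Y_0$, the second derivative of
$\tr\phi(\widetilde Y_\eta)$ is the sum of the squared moduli of the entries of
the perturbation, weighted by the divided differences of $\phi'$
\cite[Chapter~V]{Bhatia}. It follows that the first derivative of
$\frac1p\norm{f+\eta v}_p^p$ is $\Rea\ip{f^\sharp}v=0$, and that the coefficient
of $\eta^2/2$ is
\[
  \sum_{i,l\in I_+}\left(
  \frac{s_i^{p-1}-s_l^{p-1}}{s_i-s_l}
  \Bigl|\frac{v_{il}+\overline{v_{li}}}2\Bigr|^2
  +\frac{s_i^{p-1}+s_l^{p-1}}{s_i+s_l}
  \Bigl|\frac{v_{il}-\overline{v_{li}}}2\Bigr|^2\right)
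  +\sum_{s_is_l=0}k_{il}\abs{v_{il}}^2.
\]
By \eqref{eq:k-theta}, the two quotients are $k_{il}(1-\theta_p(\tau_{il}))$ and
$k_{il}(1+\theta_p(\tau_{il}))$. This gives the stated formula.
\end{proof}

\begin{lemma}[Linear observables]\label{lem:observables}
For all $Z,Z'$ and all $w\in\K_f$, we have $Zf\in\K_f$ and
\begin{align}
  \ip{Z^*f^\sharp}w&=\ip{Z^*f+\sB_fZf}w_\K,\label{eq:intertwine}\\
  [Z,Z']&=\ip{Z^*f}{Z'f}_\K-\ip{Z'^*f}{Zf}_\K.\label{eq:CCR}
\end{align}
\end{lemma}

\begin{proof}
Let $Y$ be a linear observable in the row variable. Then $(Yf)_{il}=Y_{il}s_l$
and $(Yf^\sharp)_{il}=Y_{il}s_l^{p-1}$ for $l\in I_+$, and the other entries
vanish. By \eqref{eq:k-bounds},
\[
  \norm{Yf}_\K^2\le\sum_ls_l^p\norm{Y\varphi_l}^2=\ip{Yf^\sharp}{Yf}<\infty.
\]
Formula \eqref{eq:k-theta} gives
$k_{il}\bigl(s_l+\theta_p(\tau_{il})s_i\bigr)=s_l^{p-1}$. Since
$\overline{Y_{li}}=Y_{il}$ for $i,l\in I_+$, this is \eqref{eq:intertwine} for
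$Z=Y$. The column variable is treated in the same way, and both sides of
\eqref{eq:intertwine} are complex linear in $Z$.

To get \eqref{eq:CCR}, take $w=Z'f$, exchange $Z$ and $Z'$, and subtract. The
terms with $\sB_f$ cancel by symmetry, and $\ip{f^\sharp}f=1$.
\end{proof}

Call $Z$ \emph{centered} if $\ip{f^\sharp}{Zf}=0$. For a linear observable $Y$
the number $\ip{f^\sharp}{Yf}$ is real, so $Y$ can be centered by subtracting a
real constant. Put
\[
  \V_f:=\{Yf:\ Y\text{ a centered linear observable}\}.
\]
This space is orthogonal to $f$ in $\K_f$. By \eqref{eq:CCR} it is symplectic,
of real dimension $2(a+b)$, and the map $Y\mapsto Yf$ is injective.

\begin{proposition}\label{prop:one-function}
Let $L_f=L_{\V_f}$. Then $\tr(\sB_fL_f)\le0$. If $L_f=0$, then $f=g\otimes f'$,
where $g$ is a Gaussian on $\R^{a+b}$ and $f'\in\C^{a'}\otimes\C^{b'}$.
\end{proposition}

\begin{proof}
We embed $\K_f$ isometrically in a sum of copies of $\C^2$ as follows.
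\begin{itemize}
\item An unordered pair of distinct indices in $I_+$, labeled so that
$s_i\ge s_l$, contributes $\sqrt{k_{il}}\,(v_{li},v_{il})$, with
$\tau=s_l/s_i$.
\item An index $i\in I_+$ contributes $\sqrt{k_{ii}/2}\,(v_{ii},v_{ii})$, with
$\tau=1$.
\item An entry with $s_i=0$ contributes $\sqrt{k_{il}}\,(v_{il},0)$, and an
entry with $s_l=0$ contributes $\sqrt{k_{il}}\,(0,v_{il})$, both with $\tau=0$.
\end{itemize}
Then $\sB_f$ is the restriction of $\bigoplus\theta_p(\tau_\nu)\Sigma$. If $Y$
is a row observable and $v=Yf$, then
$(v_{li},v_{il})=(s_iY_{li},s_l\overline{Y_{li}})$, the diagonal entries are
real, and $v_{il}=0$ when $s_l=0$. Thus $Yf\in\K_{\rm row}$. Likewise column
observables give vectors in $\K_{\rm col}$. Enlarging the ambient space does not
change $L_f$, so Lemma~\ref{lem:norm} proves the first claim.

If $L_f=0$, then $\V_f$ is a complex subspace of complex dimension $a+b$. Hence
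the centered $Z$ with $Zf=0$ form a complex space of dimension $a+b$. This space
contains no nonzero multiplication operator. It therefore has a basis
$\partial_\alpha-\ell_\alpha(x)$, $1\le\alpha\le a+b$, with $\ell_\alpha$
affine. The equations $\partial_\alpha f=\ell_\alpha f$ force
$\ell_\alpha=\partial_\alpha P$ for a quadratic polynomial $P$, and then
$e^{-P}f$ is constant.
\end{proof}

\subsection{Step 3: maximizers are Gaussian}

Assume first that $\Xi$ is a Gaussian, that all $p_j>1$, and that $\Xi'$ is a
nonzero vector in a finite-dimensional space
$\bigotimes_j(\C^{a_j'}\otimes\C^{b_j'})$. Put
\[
  \Lambda(f_1,\dots,f_k)=\ip{\Xi\otimes\Xi'}{f_1\otimes\dots\otimes f_k}.
\]
The vector $\Xi\otimes\Xi'$ is a norm limit of finite sums of product vectors,
so $\Lambda$ is jointly weakly continuous on bounded subsets of $L^2$. The unit
ball of $S_{p_j}$ is weakly compact in $L^2$. Hence $\abs\Lambda$ attains its
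maximum $C>0$ on the product of these balls. Let $f=(f_1,\dots,f_k)$ be any
maximizer, with phases chosen so that $\Lambda(f)=C$.

We write $\Lambda[v_j]$ and $\Lambda[v_j,w_l]$ for the value of $\Lambda$ when
the indicated entries of $f$ are replaced. Uniqueness of the norming functional
gives
\begin{equation}\label{eq:EL}
  \Lambda[v_j]=C\ip{f_j^\sharp}{v_j}.
\end{equation}
So $f_j^\sharp$ is obtained by integrating a Schwartz function against $L^2$
functions of the other variables, and is itself Schwartz. Thus Step~2 applies to
each $f_j$, and $C=C(\Xi\otimes\Xi')$.

Let $\K_j$ be the orthogonal complement of $\C f_j$ in $\K_{f_j}$, and put
\[
  \K=\bigoplus_j\K_j,\qquad \V=\bigoplus_j\V_{f_j},\qquad
  L=L_\V=\bigoplus_jL_{f_j}.
\]
Let $\sB$ be the compression of $\bigoplus\sB_{f_j}$ to $\K$. Define a bounded
symmetric antilinear operator $\sA$ on $\K$ by
\[
  \ip{\sA v}w_\K=\frac1C\sum_{j\ne l}\Lambda[v_j,w_l],
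\]
and put $\sX=\sA+\sB$. By \eqref{eq:EL}, for $v\in\K$,
\[
  \Lambda(f+\eta v)=C\Bigl(1+\frac{\eta^2}2\ip{\sA v}v_\K\Bigr)+O(\eta^3).
\]
Maximality and Lemma~\ref{lem:expansion} give
$\Rea\ip{\sX v}v_\K\le\norm v_\K^2$ on a dense subspace of $\K$, hence on $\K$.
Replacing $v$ by $iv$ changes the sign of the left side. Therefore
\begin{equation}\label{eq:contraction}
  \norm\sX\le1.
\end{equation}

We now use that $\Xi$ is a Gaussian. The operators $Z$ on $\R^m$ with
$Z^*\Xi=0$ form a complex space of dimension $m$. If $Z\ne0$ is one of them,
then $Z\Xi\ne0$, since a nonzero linear observable is injective on Schwartz
functions. Thus
\begin{equation}\label{eq:positive}
  [Z^*,Z]=\norm{Z\Xi}_2^2/\norm\Xi_2^2>0.
\end{equation}
Write $Z=c+\sum Z_j$, where $Z_j$ acts on the variables of $f_j$ and is centered
for $f_j$. The identity $\ip{\Xi\otimes\Xi'}{Z(f_1\otimes\dots\otimes f_k)}=0$
and \eqref{eq:EL} give $c=0$. The same identity with $f_j$ replaced by $w_j$
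gives
\[
  \ip{Z_j^*f_j^\sharp}{w_j}+\frac1C\sum_{l\ne j}\Lambda[Z_lf_l,w_j]=0,
\]
first for Schwartz $w_j$ and then, by continuity, for all $w_j\in L^2$. Put
$Zf=(Z_jf_j)_j$ and $Z^*f=(Z_j^*f_j)_j$, which are vectors in $\K$. Summing over
$j$ and using \eqref{eq:intertwine}, we obtain
\[
  \sX(Zf)=-Z^*f.
\]
By \eqref{eq:CCR} and \eqref{eq:positive},
$\norm{Zf}_\K^2-\norm{Z^*f}_\K^2=[Z^*,Z]>0$. Write $Z=Y+iY'$ with $Y,Y'$ linear
observables. The pairs $(Yf,Y'f)$ form a subspace of $\V\times\V$ of real
dimension $2m=\dim\V$, and we have just checked \eqref{eq:graph} for them.

Suppose that $L\ne0$. Then \eqref{eq:contraction} and Lemma~\ref{lem:kernel}
give $\tr(\sX L)>0$. But $L$ is block diagonal and the diagonal blocks of $\sA$
vanish. So Proposition~\ref{prop:one-function} gives
\[
  \tr(\sX L)=\sum_j\tr(\sB_{f_j}L_{f_j})\le0,
\]
a contradiction. Hence $L=0$, and $f_j=g_j\otimes f_j'$ with $g_j$ Gaussian.
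Schatten norms are multiplicative on such products, so
\begin{equation}\label{eq:upper}
  C(\Xi\otimes\Xi')\le G(\Xi)\,C(\Xi').
\end{equation}
The choice $\Xi'=1\in\C$ proves the last assertion of Theorem~\ref{thm:main}.

It remains to remove the three extra assumptions from \eqref{eq:upper}. If
$p_j=1$, the unit ball of $S_1$ is the closed convex hull of the unit product
vectors. We may then replace $f_j$ by two functions with exponent two, one of
the row variable and one of the column variable. This preserves the constants
$C$ and does not increase $G$.

Next let $\Xi$ be a Gaussian kernel. The operator $e^{-\varepsilon N}$ preserves
Gaussians. It also contracts each $\norm\cdot_{p_j}$, since it is a product of a
row contraction and a column contraction. Hence
$G(e^{-\varepsilon N}\Xi)\le G(\Xi)$. Apply \eqref{eq:upper} to
$e^{-\varepsilon N}\Xi$ and fixed test functions, and let $\varepsilon\to0$.

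Finally let $\Xi'$ be a tempered distribution. By density in the Schwartz space,
it suffices to use test functions with a finite Hermite expansion in the
variables of $\Xi'$. They only see a finite-dimensional compression of $\Xi'$,
whose constant is at most $C(\Xi')$.

Thus \eqref{eq:upper} holds in general. With $\Xi'=1$ it gives $C(\Xi)=G(\Xi)$.
Product test functions give $C(\Xi\otimes\Xi')\ge C(\Xi)C(\Xi')$, and
Theorem~\ref{thm:main} is proved.

\subsection{Step 4: convexity on the set of Gaussians}

We use the following standard facts; see \cite{Holevo,Serafini}, and
\cite{BoRe} for the third.
\begin{enumerate}
\item[(i)] The pure covariance matrices are the positive definite symplectic
matrices. They smoothly parametrize the even Gaussians, up to scalars. Every
Gaussian is a phase space translate of an even one, and translations preserve
Schmidt coefficients. Every covariance matrix dominates a pure one.
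\item[(ii)] If $g,h$ are Gaussian unit vectors, then
$\abs{\ip hg}^{-4}\ge\det\frac12(\gamma_h+\gamma_g)$, with equality when both
are even.
\item[(iii)] Gaussian unitaries acting separately on the row and column
variables bring a Gaussian unit vector to a product of vacuum modes and two-mode
squeezed vectors. A squeezed factor with parameter $r\ge0$ has Schmidt
coefficients $\tanh^lr/\cosh r$, $l\ge0$, and covariance matrix $e^{2r\Sigma}$
on $\C^2=\R^4$.
\end{enumerate}

\begin{lemma}[Geodesics]\label{lem:geodesic}
Let $\gamma_0,\gamma_1$ be pure, and put
\[
  \gamma_t=\gamma_0^{1/2}e^{2tL}\gamma_0^{1/2},
  \qquad
  L=\tfrac12\log\bigl(\gamma_0^{-1/2}\gamma_1\gamma_0^{-1/2}\bigr).
\]
Then $\gamma_t$ is pure and $\gamma_{1/2}\preceq\frac12(\gamma_0+\gamma_1)$. If
$g_t$ is a Gaussian unit vector with covariance $\gamma_t$, then
\[
  S(g_t),\qquad \log\norm{g_t}_p\quad(1<p\le2),\qquad
  \log\det(\gamma'+\gamma_t)\quad(\gamma'\succ0)
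\]
are convex functions of $t$.
\end{lemma}

\begin{proof}
Real powers of a positive definite symplectic matrix are symplectic, and
$2e^L\preceq1+e^{2L}$. This proves the first two claims.

Let $U$ equal $1$ on the row phase space and $-1$ on the column phase space, and
put $U_t=e^{tL}\gamma_0^{1/2}U\gamma_0^{-1/2}e^{-tL}$. The matrix $\abs{U_t}^2$
is similar to $U\gamma_tU\gamma_t^{-1}$, whose spectrum is unchanged by the
unitaries in (iii). Thus each squeezed factor of $g_t$ contributes the singular
values $e^{2r},e^{2r},e^{-2r},e^{-2r}$ to $U_t$, and all other singular values
equal one. By Lemma~\ref{lem:three-lines}, $\sum_i\phi(r_i)$ is convex in $t$
whenever $\phi$ is convex and nondecreasing on $[0,\infty)$ with $\phi(0)=0$.
Both $\log\norm{g_t}_p$ and $S(g_t)$ are sums of this form. Indeed, (iii) gives
\[
  \phi'(r)=\theta_p(\tanh r)
  \qquad\text{and}\qquad
  \phi'(r)=\frac{2y}{\sinh y},\quad y=\log\coth r,
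\]
respectively, and these functions are nonnegative and nondecreasing in $r$.

Finally, expand $\det(\gamma_0^{-1/2}\gamma'\gamma_0^{-1/2}+e^{2tL})$ in
principal minors in an eigenbasis of $L$. The result is a sum of exponentials in
$t$ with positive coefficients, so its logarithm is convex.
\end{proof}

\begin{proposition}[Critical points are maximizers]\label{prop:critical}
Let $1<p_j\le2$, and let $\Xi,f_1,\dots,f_k$ be even Gaussians with
$\norm{f_j}_{p_j}=1$. If \eqref{eq:EL} holds for all $j$, with $\Xi'=1$ and some
$C>0$, then $C(\Xi)=C$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:main} and facts (i) and (ii), it suffices to compare $f$
with other tuples of even Gaussians. Join $f$ to such a tuple, up to scalars, by
a smooth path $f(t)$, $0\le t\le1$, whose covariance matrices follow the
geodesics above. By (ii) and Lemma~\ref{lem:geodesic},
\[
  h(t)=\sum_j\log\norm{f_j(t)}_{p_j}-\log\abs{\Lambda(f(t))}
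\]
is convex. We have $\norm{f_j(t)}_{p_j}\ge\abs{\ip{f_j^\sharp}{f_j(t)}}$, while
\eqref{eq:EL} gives $\Lambda(f(t))=C\prod_j\ip{f_j^\sharp}{f_j(t)}+O(t^2)$.
Hence $h(t)\ge h(0)-O(t^2)$, and convexity yields $h(1)\ge h(0)=-\log C$.
\end{proof}

\subsection{Step 5: the quantum Weissler criterion}

Put $\kappa=1/(2\sinh(\beta/2))$ and $J(u',u'')=(-u'',u')$ for $u',u''\in\C^n$.
The commutation relations and Wick's formula give
$\tr\sigma(u\cdot R)^2=\kappa\cosh(\beta/2)\,u\cdot u$ and, for $0<t<1$,
\begin{align}
  \sigma^t(u\cdot R)\sigma^{-t}
  &=\bigl(\cosh(t\beta)\,u+i\sinh(t\beta)\,Ju\bigr)\cdot R,
  \label{eq:modular}\\
  \tr(\sigma^{1-t}e_u\sigma^te_v)
  &=\exp\bigl(\kappa\cosh(\tfrac\beta2-t\beta)\,u\cdot v
   +i\kappa\sinh(\tfrac\beta2-t\beta)\,Ju\cdot v\bigr).\label{eq:wick}
\end{align}
For $1<s<\infty$ write $e_u^s=\sigma^{1/2s}e_u\sigma^{1/2s}$ and
\[
  D_s[u]=(D_s)_{11}\abs{\Rea u}^2+(D_s)_{22}\abs{\Ima u}^2.
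\]

\begin{lemma}[Norms of exponentials]\label{lem:exponentials}
Up to nonzero scalars, the kernels of the operators $e_u^s$ are exactly the
phase space translates of the kernel of $\sigma^{1/s}$. Moreover,
\[
  \norm{e_u^s}_s=\exp\bigl(\tfrac\kappa2D_s[u]\bigr).
\]
\end{lemma}

\begin{proof}
Put $x=\beta/2s$ and $x'=\beta/2s'$. The translates are
$W=e^{i\xi\cdot R}\sigma^{1/s}e^{i\eta\cdot R}$ with $\xi,\eta\in\R^{2n}$. By
\eqref{eq:modular}, $e_u^s=cW$ for a scalar $c$, where
\[
  u=\sinh x\,J(\xi-\eta)+i\cosh x\,(\xi+\eta).
\]
This is a real linear bijection from $\R^{4n}$ onto $\C^{2n}$. Since
$\norm W_s=1$ and $\tr(\sigma^{1/s'}e_u^s)=\tr\sigma e_u=1$, we have
$\norm{e_u^s}_s=\abs c=\abs{\tr\sigma^{1/s'}W}^{-1}$. By \eqref{eq:wick},
\begin{align*}
  \frac2\kappa\log\abs c
  &=\cosh(x'+x)(\abs\xi^2+\abs\eta^2)+2\cosh(x'-x)\,\xi\cdot\eta\\
  &=\sinh x\sinh x'\,\abs{\xi-\eta}^2+\cosh x\cosh x'\,\abs{\xi+\eta}^2
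  =D_s[u].\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weissler}]
The matrix condition says that $D_q[zu]\le D_p[u]$ for all $u$. By
Lemma~\ref{lem:exponentials} it is necessary.

Assume that it holds. By continuity it suffices to treat $T_{rz}$ with $0<r<1$.
For $w=(u,v)$ let $\epsilon_w$ be the tensor product of the kernels of $e_u^p$
and $e_v^{q'}$. By \eqref{eq:wick},
\[
  \lambda(w):=\tr\bigl(e_{rzu}^q\,e_v^{q'}\bigr)=\exp(\kappa rz\,u\cdot v).
\]
Since $D_{q'}=D_q^{-1}$, we have $2\Rea(zu\cdot v)\le D_p[u]+D_{q'}[v]$.
Translations preserve all Schatten norms, so Lemma~\ref{lem:exponentials} gives
\begin{equation}\label{eq:decay}
  \abs{\lambda(w)}<\norm{\epsilon_w}_2/\norm{\epsilon_0}_2\qquad(w\ne0).
\end{equation}

We claim that $\lambda(w)=\ip\Xi{\epsilon_w}$ for an even Gaussian $\Xi$. Let
$a^*$ be the vector of creation operators for the even Gaussian $\epsilon_0$. By
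Lemma~\ref{lem:exponentials}, $\epsilon_w=c(w)\,e^{\zeta\cdot a^*}\epsilon_0$,
where $w\mapsto\zeta$ is a real linear bijection. The function
$c(w)=\ip{\epsilon_0}{\epsilon_w}/\norm{\epsilon_0}_2^2$ is the exponential of a
complex quadratic form, by Wick's formula. Also
$\zeta_\alpha=\ip{a_\alpha^*\epsilon_0}{\epsilon_w}/\ip{\epsilon_0}{\epsilon_w}$
is holomorphic in $w$, so $\zeta$ is complex linear. Thus
$\lambda(w)/c(w)=\exp(\frac12\zeta\cdot Q\zeta)$ for a complex symmetric matrix
$Q$. Inequality \eqref{eq:decay} says that
$\Rea(\zeta\cdot Q\zeta)<\abs\zeta^2$ for $\zeta\ne0$, that is, $\norm Q<1$.
Hence
\[
  \Xi=\norm{\epsilon_0}_2^{-2}\exp(\tfrac12a^*\cdot\overline Qa^*)\,\epsilon_0
\]
is an even Gaussian with the required property.

Let $\Lambda$ be the bilinear form of $\Xi$. Since
$\lambda(u,0)=\lambda(0,v)=1$ and the translates of a Gaussian are total in
$L^2$,
\[
  \Lambda(f,\sigma^{1/q'})=\tr(\sigma^{1/p'}f),
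  \qquad
  \Lambda(\sigma^{1/p},g)=\tr(\sigma^{1/q}g).
\]
These are the equations \eqref{eq:EL} for the pair
$(\sigma^{1/p},\sigma^{1/q'})$, with $C=1$. By
Proposition~\ref{prop:critical}, $\abs{\Lambda(f,g)}\le\norm f_p\norm g_{q'}$.
For $X$ in the span of the $e_u$, totality also gives
\[
  \Lambda(\sigma^{1/2p}X\sigma^{1/2p},g)
  =\tr\bigl(\sigma^{1/2q}(T_{rz}X)\sigma^{1/2q}g\bigr).
\]
The theorem follows by taking the supremum over $\norm g_{q'}\le1$.
\end{proof}

\subsection{Step 6: channels and entanglement}

\begin{proof}[Proof of Theorem \ref{thm:channels}\textup{(a)}]
The kernels of $V$ and $\Phi$ are Gaussian kernels, since their regularizations
are given by Gaussian integrals. For $p\le2\le q$, apply Theorem~\ref{thm:main}
to $\Phi$. The Gaussian input $f$ can be taken positive: $\abs f$ and
$\abs{f^*}$ are multiples of Gaussian states, and complete positivity gives
$\norm{\Phi f}_q^2\le\norm{\Phi\abs f}_q\norm{\Phi\abs{f^*}}_q$.

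For $p=1$, the same inequality and convexity show that, for any channel,
$\norm\Phi_{1\to q}$ is the supremum of $\norm{V\psi}_{2q}^2$ over unit vectors
$\psi$. Here the output is the row space and the environment is the column
space. Since $2q\ge2$, Theorem~\ref{thm:main} applies to $V$, with $\Xi'$ the
kernel of a Stinespring isometry of $\Psi$.
\end{proof}

\begin{proposition}[The entropy limit]\label{prop:entropy}
Let $H\succ0$ be a matrix on the phase space of a bipartite system, and let
$\psi$ be a unit vector with finite second moments. There is a Gaussian unit
vector $g$ with
\[
  S(g)+\ip g{\widehat Hg}\le S(\psi)+\ip\psi{\widehat H\psi}.
\]
\end{proposition}

\begin{proof}
Denote the right side by $K$. For small $t>0$ put $1/p=1/2+t$. For a unit vector
$h$, the number $t^{-1}\log\norm h_p$ is the R\'enyi entropy of order $p/2$ of
its marginal, so it is at least $S(h)$. Finite second moments imply
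$\sum i^{1/a}s_i^2<\infty$ for the decreasing Schmidt coefficients of $\psi$,
where $a$ is the number of row modes. Hence $\psi\in S_{p_0}$ for some $p_0<2$,
and $t^{-1}\log\norm\psi_p\to S(\psi)$ as $t\to0$.

By Williamson's theorem and Mehler's formula, $\widehat H$ has compact resolvent
and the kernel of $e^{-t\widehat H}$ is a Gaussian. Theorem~\ref{thm:main}
provides a Gaussian unit vector $g_t$ with
\[
  \frac{\norm{e^{-t\widehat H}g_t}_2}{\norm{g_t}_p}
  \ge\frac{\norm{e^{-t\widehat H}\psi}_2}{\norm\psi_p}
  \ge e^{-t(K+o(1))}.
\]
The second inequality is Jensen's. Using $-\log y\ge1-y$, we get
\[
  S(g_t)+\Bigl\langle g_t,\frac{1-e^{-2t\widehat H}}{2t}\,g_t\Bigr\rangle
  \le K+o(1).
\]
In particular, the squared norm of the part of $g_t$ in the spectral subspace
$\{\widehat H>\lambda\}$ has upper limit at most $K/\lambda$. So a sequence
$g_t$, $t\to0$, converges in $L^2$ to a unit vector $g$. Fatou's lemma and the
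lower semicontinuity of entropy give the desired inequality.

The Bargmann transforms of the $g_t$ are exponentials of polynomials of degree
at most two, and they converge locally uniformly to a nonzero limit. By
Hurwitz's theorem the limit has no zeros, so suitable logarithms converge as
well. Hence $g$ is Gaussian.
\end{proof}

\begin{lemma}\label{lem:EG}
The function $E_G$ is nonincreasing, lower semicontinuous, and convex. If
$\gamma$ is a covariance matrix of two bipartite systems taken together, with
diagonal blocks $\gamma',\gamma''$, then
\begin{equation}\label{eq:superadditive}
  E_G(\gamma)\ge E_G(\gamma')+E_G(\gamma'').
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity is clear. The pure matrices below a given matrix form a compact
set, on which the entropy is continuous. This gives attainment and lower
semicontinuity. Lemma~\ref{lem:geodesic}, applied to two minimizers, gives
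midpoint convexity, and hence convexity.

Let $\gamma_0\preceq\gamma$ be a minimizer. Let $\Theta$ equal $1$ on the phase
space of the first system and $-1$ on that of the second, and put
$\gamma_1=\Theta\gamma_0\Theta$. This matrix is pure and has the same
entanglement entropy. The midpoint $\gamma_{1/2}$ is the geometric mean of
$\gamma_0$ and $\gamma_1$, which is symmetric in its arguments, so it commutes
with $\Theta$. It is therefore a direct sum of two pure matrices. By
Lemma~\ref{lem:geodesic}, its entanglement entropy is at most $E_G(\gamma)$, and
$\gamma_{1/2}\preceq\frac12(\gamma+\Theta\gamma\Theta)=\gamma'\oplus\gamma''$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channels}\textup{(b)}]
We first show that
\begin{equation}\label{eq:pure}
  S(\psi)\ge E_G(\gamma_\psi)
\end{equation}
for every unit vector with finite second moments. After a translation, $\psi$
has mean zero. For $\delta>0$ the matrix $\gamma=\gamma_\psi+\delta I$ is an
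interior point of the set of covariance matrices. So $E_G$ has a subgradient
$-H$ at $\gamma$, and $H\succeq0$ by monotonicity. Every Gaussian unit vector
$g$ then satisfies
\[
  S(g)+\tr H\gamma_g\ge E_G(\gamma)+\tr H\gamma
  \ge E_G(\gamma)+\tr H\gamma_\psi.
\]
Note that $\ip h{\widehat Hh}\ge\tr H\gamma_h$, with equality for mean zero.
Apply Proposition~\ref{prop:entropy} to $H+\varepsilon I$ and let
$\varepsilon\to0$. This gives $S(\psi)\ge E_G(\gamma_\psi+\delta I)$, and
\eqref{eq:pure} follows by lower semicontinuity.

If $\rho$ has covariance $\gamma$ and is the barycenter of $\pi$, then
$\int\gamma_\psi\dd\pi\preceq\gamma$. By \eqref{eq:pure}, Jensen's inequality,
and monotonicity, $\int S(\psi)\dd\pi\ge E_G(\gamma)$. Conversely, a Gaussian
state with covariance $\gamma\succeq\gamma_g$ is a Gaussian mixture of
translates of $g$, so equality holds for Gaussian states. Additivity follows
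from \eqref{eq:superadditive}, since product decompositions give the opposite
inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:channels}\textup{(c)}]
The isometry $V$ sends a covariance matrix $\gamma$ to
$\widetilde\gamma=M(\gamma\oplus I)M^{\mathsf T}$, with $M$ symplectic. If a
pure covariance matrix lies below $\gamma\oplus I$, then its second marginal is
the vacuum, so it has the form $\gamma_0\oplus I$. Therefore, for the splitting
into output and environment,
\begin{equation}\label{eq:channel-EG}
  E_G(\widetilde\gamma)
  =\min\{s_\Phi(\gamma_0):\gamma_0\text{ pure},\ \gamma_0\preceq\gamma\}.
\end{equation}
Gaussian states maximize entropy for a given covariance matrix, and entropy is
concave. Hence $s_\Phi$ is concave. By Lemma~\ref{lem:EG}, so is
$c(\gamma):=s_\Phi(\gamma)-E_G(\widetilde\gamma)$.

Consider an admissible ensemble for $n$ uses. By concavity of entropy we may
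assume that it consists of pure states. Let $\gamma^1,\dots,\gamma^n$ be the
covariance matrices of the marginals of its barycenter $\rho$. Subadditivity of
entropy gives $S(\Phi^{\otimes n}\rho)\le\sum s_\Phi(\gamma^i)$. The isometry
$V^{\otimes n}$ maps the ensemble to a pure decomposition of
$V^{\otimes n}\rho\,(V^{\otimes n})^*$. By part (b) and
\eqref{eq:superadditive}, the average output entropy is at least
$\sum E_G(\widetilde{\gamma^i})$. So the quantity defining $\chi_n$ is at most
\[
  \sum_ic(\gamma^i)\le n\,c(\overline\gamma),
  \qquad
  \overline\gamma=\frac1n\sum_i\gamma^i,
  \qquad
  \tr H\overline\gamma\le\mathcal E.
\]
Together with \eqref{eq:channel-EG}, this is the required upper bound. The
maximum in (c) exists by compactness. For a maximizing pair, use independently
on each input the translates of the pure Gaussian with covariance $\gamma_0$,
distributed so that their barycenter is the Gaussian state with mean zero and
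covariance $\gamma$. This ensemble attains the bound.
\end{proof}

\end{document}
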